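\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CG}{\mathcal G}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Linearity of automorphism groups of graph groups]{On the linearity of automorphism groups of graph groups and of graph manifold groups}
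\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Charney's question of when the automorphism group of a right-angled Artin group $A_\Gamma$ is linear, and answer it for every graph $\Gamma$ without a separating intersection of links: $\Aut(A_\Gamma)$ is linear if and only if every vertex that dominates one of its neighbours is central. The necessity of this condition holds for all graphs. Its sufficiency comes from a combination lemma for groups acting on trees, applied to certain unipotent representations; along the way we show that Gersten's free-by-cyclic group is linear. As a further application, we prove that fundamental groups of closed graph manifolds are linear. Together with known results, this implies that the fundamental group of every compact $3$-manifold is linear.
\end{abstract}

\maketitle

\section{Introduction}

A group is \emph{linear} if it embeds in $\GL(d,K)$ for some $d$ and some field $K$. Among the automorphism groups of right-angled Artin groups $A_\Gamma$, both behaviours occur. The groups $\GL(n,\Z)$ are linear, and so is $\Aut(F_2)$ \cite{DFG,Krammer}, while $\Aut(F_n)$ is not linear for $n\ge 3$, by a theorem of Formanek and Procesi \cite{FP}. Charney \cite[Problem 14]{Charney} asked for which graphs $\Gamma$ the group $\Aut(A_\Gamma)$ is linear.

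Aramayona and Mart\'inez-P\'erez \cite{AMP} addressed this question alongside those of virtual indicability and property (T). As usual, say that a vertex $w$ \emph{dominates} a vertex $v$, and write $v\le w$, if $\lk(v)\subset\st(w)$. They showed that the argument of \cite{FP} applies whenever $\Gamma$ has three pairwise non-adjacent vertices, one of which is dominated by the other two. Such a triple is a special case of a \emph{separating intersection of links}, or SIL; see section \ref{s:defs}. Graphs with no SIL form the class for which Sale \cite{Sale} determined when $\Out(A_\Gamma)$ has property (T). In this paper we settle the linearity problem for the same class.

\subsection{Non-linearity}
We begin with an obstruction that is valid for every graph. A vertex is \emph{central} if it is adjacent to all other vertices. We say that $\Gamma$ has property (C) if the following holds:
\begin{enumerate}
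\item[(C)] If $v,w$ are adjacent vertices with $v\le w$, then $w$ is central.
\end{enumerate}

\begin{theorem}\label{thm-non}
Let $\Gamma$ be a finite simplicial graph that does not have property {\rm(C)}. Then $\Aut(A_\Gamma)$ is not linear over any field.
\end{theorem}

For instance, $\Aut(\Z*\Z^2)$ is not linear, although its defining graph has no SIL.

\subsection{Linearity}
In the absence of SILs there is no other obstruction.

\begin{theorem}\label{thm-main}
Let $\Gamma$ be a finite simplicial graph with no SIL. The following are equivalent:
\begin{itemize}
\item[i)] $\Gamma$ has property {\rm(C)},
\item[ii)] $\Aut(A_\Gamma)$ is linear over $\C$,
\item[iii)] $\Aut(A_\Gamma)$ is linear over some field.
\end{itemize}
\end{theorem}

When $\Gamma$ has no SIL, the partial conjugations generate a right-angled Artin group \cite{CRSV}, and such groups are linear \cite{Humphries,HW}. The difficulty in Theorem \ref{thm-main} therefore lies with the transvections between non-adjacent vertices. These give rise to \emph{Gersten's group}
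$$F(a,x,y)\rtimes\Z,\qquad a\mapsto a,\quad x\mapsto xa,\quad y\mapsto ya^2 .$$
This group has no proper semisimple action on a CAT(0) space \cite{Gersten}, and it is not linear in positive characteristic \cite{Button}. We will show that it is linear over $\C$. More generally:

\begin{theorem}\label{thm-twist}
Let $F$ be the free group on $a,x_1,\dots,x_m$, and let $H\cong\Z^{2m}$ be the group of automorphisms of $F$ that fix $a$ and send each $x_i$ to an element of the form $a^{k_i}x_ia^{l_i}$. Then $F\rtimes H$ is linear over $\C$. In particular, Gersten's group is linear.
\end{theorem}

\begin{example}
Let $\Gamma$ consist of a cycle with consecutive vertices $p_1,x,p_2,q,q',p_3,y,p_4,r,r'$, and a further vertex $a$ joined to $p_1,\dots,p_4$. This graph has no SIL, and no vertex dominates a neighbour. Since $a$ dominates both $x$ and $y$, the group $\Aut(A_\Gamma)$ contains Gersten's group. It is thus linear over $\C$, but over no field of positive characteristic.
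\end{example}

\begin{remark}
We do not answer Charney's question for all graphs. If $\Gamma$ is a disjoint union of three pentagons, then $\Aut(A_\Gamma)$ contains the group of basis-conjugating automorphisms of $F_3$. The linearity of that group is an open problem \cite{Bardakov,Sysoeva}, and our methods do not decide it.
\end{remark}

\subsection{A further application}
The proofs of Theorems \ref{thm-main} and \ref{thm-twist} rest on Lemma \ref{lem-tree}, which builds faithful representations of a group acting on a tree. Its input is a collection of representations, possibly far from faithful, in which matrix coefficients tell the edge groups apart from the adjacent vertex groups. The lemma also applies to a problem about $3$-manifolds.

It is a long-standing question whether fundamental groups of compact $3$-manifolds are linear. By geometrization and the work of Agol, Liu, Przytycki and Wise, the question reduces to closed graph manifolds that carry no metric of non-positive curvature; see \cite{AFW} for an account. The fundamental groups of some of these manifolds contain non-trivial elements that are virtually unipotent in every representation \cite{Douba}, so that, as for Gersten's group, unipotent elements cannot be avoided.

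\begin{theorem}\label{thm-graph}
The fundamental group of every closed graph manifold is linear over $\C$.
\end{theorem}

\begin{corollary}\label{cor-3m}
The fundamental group of every compact $3$-manifold is linear over $\C$.
\end{corollary}

We are not aware of an earlier proof of Theorem \ref{thm-twist} or Theorem \ref{thm-graph}.

Several ingredients are borrowed. Deforming a representation by matrices that centralize the edge groups is the bending construction \cite{JM}. Proving faithfulness through the leading coefficient in a transcendental parameter goes back to work on amalgams by Wehrfritz \cite{Wehrfritz} and Shalen \cite{Shalen}. Proposition \ref{prop-gp} is an equivariant version of the linearity of graph products \cite{HW,BN}, and the auxiliary graph in section \ref{s:main} is that of Charney, Ruane, Stambaugh and Vijayan \cite{CRSV}.

\medskip

The paper is organized as follows. Section \ref{s:defs} contains the definitions, and section \ref{s:non} the proof of Theorem \ref{thm-non}. In section \ref{s:tree} we prove the combination lemma. Sections \ref{s:twist}, \ref{s:main} and \ref{s:graph} contain the proofs of Theorems \ref{thm-twist}, \ref{thm-main} and \ref{thm-graph}, in that order. The last of these depends only on section \ref{s:tree}.

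\section{Definitions}\label{s:defs}

\subsection{Graphs}
Let $\Gamma$ be a finite simplicial graph. We identify a set of vertices with the full subgraph that it spans. The \emph{link} $\lk(v)$ is the set of neighbours of $v$, and the \emph{star} is $\st(v)=\lk(v)\cup\{v\}$. If $v,w$ are distinct and non-adjacent, then $v\le w$ means that $\lk(v)\subset\lk(w)$.

Following \cite{GPR}, we say that $\Gamma$ has a \emph{SIL} if there are distinct non-adjacent vertices $v,w$ such that some connected component of $\Gamma-(\lk(v)\cap\lk(w))$ contains neither $v$ nor $w$.

\subsection{Graph products}
Given a group $F_v$ for each vertex $v$ of a graph $\Lambda$, their \emph{graph product} is the quotient of their free product by the relations $[F_u,F_v]=1$, for $u,v$ adjacent. The right-angled Artin group $A_\Gamma$ is the graph product over $\Gamma$ of infinite cyclic groups, whose generators we identify with the vertices. Its centre is generated by the central vertices.

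\subsection{Automorphisms}
For $g\in A_\Gamma$ we write $\iota_g$ for the inner automorphism $h\mapsto ghg^{-1}$. We use two further types of automorphisms.
\begin{itemize}
\item If $v\ne w$ and $v\le w$, the \emph{transvection} $t_{vw}$ sends $v$ to $vw$ and fixes the other vertices.
\item If $C$ is a component of $\Gamma-\st(v)$, the \emph{partial conjugation} $\pi_{v,C}$ sends each $u\in C$ to $vuv^{-1}$ and fixes the other vertices. Note that $\prod_C\pi_{v,C}=\iota_v$.
\end{itemize}
It follows from the theorem of Laurence and Servatius \cite{Laurence,Servatius} that these generate a subgroup $\SAut^0(A_\Gamma)$ of finite index in $\Aut(A_\Gamma)$; see \cite{AMP}. Recall that a group with a linear subgroup of finite index is linear over the same field.

\section{Proof of Theorem \ref{thm-non}}\label{s:non}

The argument is a variant of Jacobson's lemma on commutators that commute with one of their entries.

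\begin{proof}[Proof of Theorem \ref{thm-non}]
Let $v,w$ be adjacent vertices with $v\le w$, and let $z\notin\st(w)$. Suppose that $\Aut(A_\Gamma)$ has a faithful representation over an algebraically closed field, and denote by $T,V,W,Z$ the images of $t_{vw},\iota_v,\iota_w,\iota_z$. Then $W$ commutes with $T$ and $V$, the matrix $Z$ commutes with $T$, and
$$V^{-1}TV=WT.$$
Moreover, $W$ and $Z$ generate a free group of rank two.

On each of its generalized eigenspaces $W$ is a commutator, and so has determinant $1$. Its eigenvalues are therefore roots of unity. Replacing $T$ and $W$ by $T^m$ and $W^m$ for a suitable $m\ge1$ preserves everything said so far, and makes $W$ unipotent. As $W$ has infinite order, the characteristic is zero.

Put $N=\log W$. The map $Y\mapsto V^{-1}YV$ preserves the span of the matrices $N^kT$, $k\ge0$, and acts on it as multiplication by $W$. This action is unipotent, so it agrees with that of the unipotent part $V_u$ of $V$. Taking logarithms, we get $TL-LT=NT$, where $L=\log V_u$. Thus every matrix $B$ commuting with $T$ satisfies
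$$\tr(NB)=\tr(TLT^{-1}B)-\tr(LB)=0.$$
This applies to all $B$ in the algebra generated by $W^{\pm1}$ and $Z^{\pm1}$. Hence $N$ lies in the radical of the trace form of this algebra, which is an ideal consisting of nilpotent matrices. The normal closure of $W$ in $\langle W,Z\rangle$ therefore consists of unipotent matrices, and is nilpotent by Kolchin's theorem. But it is a non-abelian free group, a contradiction.
\end{proof}

\section{A combination lemma}\label{s:tree}

From now on, all abstract groups are countable and all representations are finite-dimensional and complex.

\begin{definition}
Let $H$ be a subgroup of $G$, and let $S\subset G$. We say that $H$ is \emph{separated from $S$} if there are a representation $W$ of $G$, a vector $\xi\in W$ and a covector $\eta\in W^*$, both fixed by $H$, such that
$$\eta(\xi)=0\qquad\text{and}\qquad\eta(g\xi)\ne0\ \text{ for all }g\in S.$$
We say that $H$ is \emph{separated in $G$} if it is separated from $G-H$.
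\end{definition}

We stress that $W$ must be a representation of the whole group $G$. Every element of $S$ acts non-trivially on $W$; in particular, if the trivial subgroup is separated in $G$, then $G$ is linear over $\C$.

\begin{lemma}\label{lem-basic}
\begin{itemize}
\item[i)] If $H$ is separated from $S$ and from $S'$, then it is separated from $S\cup S'$.
\item[ii)] Let $\phi:G\to G'$ be a homomorphism. If $\phi(H)\le H'$, $\phi(S)\subset S'$, and $H'$ is separated from $S'$, then $H$ is separated from $S$.
\item[iii)] If $\rho$ is a representation of $G$, then the trivial subgroup is separated from $G-\ker\rho$.
\end{itemize}
\end{lemma}

\begin{proof}
For i), take the direct sum of the two representations, the vector $\xi+\xi'$ and the covector $\eta+\lambda\eta'$. Each element of $S\cup S'$ excludes at most one value of $\lambda\in\C$. Part ii) is clear. For iii), each entry of $\rho(g)-1$ is a function of the form $\eta(g\xi)$ with $\eta(\xi)=0$, for the sum of $\rho$ and the trivial representation. Now apply i).
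\end{proof}

If $G$ acts on a tree, we denote the stabilizers of a vertex $v$ and an edge $e$ by $G_v$ and $G_e$.

\begin{lemma}\label{lem-tree}
Let $G$ act on a tree, without inversions and with finitely many orbits of edges. Suppose that $G_e$ is separated from $G_v-G_e$ whenever $v$ is an endpoint of $e$. Let $o$ be a vertex, and let $H\le G_o$ be separated from $G_o-H$. Then $H$ is separated in $G$.
\end{lemma}

\begin{proof}
We first modify the tree. Subdivide every edge once. Then, for each coset $gH$, attach a new edge $ge_0$ joining $go$ to a new leaf $gp$, so that $G_{e_0}=G_p=H$. The new tree still satisfies the hypothesis on edge stabilizers, and the two endpoints of any edge now lie in different orbits.

Next we assign a vector and a covector to each edge. For each orbit $O$ of edges, pick an edge $e\in O$, with endpoints $u,v$. By Lemma \ref{lem-basic}, there are $W_O,\xi_O,\eta_O$ separating $G_e$ from $(G_u\cup G_v)-G_e$. Let $W$ be the direct sum of the $W_O$ and of a trivial representation with a basis $\{b_O\}$ indexed by the orbits, and let $\{b_O^*\}$ be the dual basis. For $g\in G$ set
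$$\xi_{ge}=b_O+g\xi_O,\qquad\eta_{ge}=\sum_{O'\ne O}b^*_{O'}+\eta_O\circ g^{-1},$$
where each covector is extended by zero to the other summands. This assignment is well defined and equivariant, and $\eta_\varepsilon(\xi_\varepsilon)=0$ for every edge $\varepsilon$. We claim that
\begin{equation}\label{eq-adj}
\eta_\varepsilon(\xi_{\varepsilon'})\ne0\quad\text{whenever $\varepsilon\ne\varepsilon'$ have a common vertex.}
\end{equation}
If the two edges lie in different orbits, the value is $1$. Otherwise, by equivariance, we may assume that $\varepsilon$ is the chosen edge $e$ of its orbit $O$, and that $\varepsilon'=ge$. The endpoints of $e$ lie in different orbits, so $g$ fixes the common vertex. Thus $g\in(G_u\cup G_v)-G_e$, and the value is $\eta_O(g\xi_O)\neq0$.

Now orient the edges $G$-invariantly, and for $t\in\C$ put
$$R_\varepsilon=1+t\,\xi_\varepsilon\otimes\eta_\varepsilon\in\GL(W),\qquad\text{so that}\qquad R_\varepsilon^{-1}=1-t\,\xi_\varepsilon\otimes\eta_\varepsilon.$$
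If the geodesic from a vertex $u$ to a vertex $v$ crosses the edges $\varepsilon_1,\dots,\varepsilon_k$, let $R(u,v)=R_{\varepsilon_1}^{\pm1}\cdots R_{\varepsilon_k}^{\pm1}$, where each sign records whether the edge is crossed in its positive direction. Since we are in a tree, $R(u,v)R(v,w)=R(u,w)$, and by equivariance $gR(u,v)g^{-1}=R(gu,gv)$. It follows that
$$\rho_t(g)=R(p,gp)\,g$$
defines a representation of $G$ on $W$. It agrees with the original one on $H$, so $\rho_t(H)$ fixes $\xi_{e_0}$ and $\eta_{e_0}$.

Let $g\notin H$. The geodesic from $p$ to $gp$ crosses edges $\varepsilon_1=e_0,\varepsilon_2,\dots,\varepsilon_k=ge_0$, with $k\ge2$. As $R_{\varepsilon_1}$ fixes $\eta_{\varepsilon_1}$ and $R_{\varepsilon_k}$ fixes $\xi_{\varepsilon_k}$, we have
$$\eta_{e_0}\big(\rho_t(g)\xi_{e_0}\big)=\eta_{\varepsilon_1}\big(R_{\varepsilon_2}^{\pm1}\cdots R_{\varepsilon_{k-1}}^{\pm1}\,\xi_{\varepsilon_k}\big).$$
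This is a polynomial in $t$, in which the coefficient of $t^{k-2}$ is
$$\pm\prod_{i=1}^{k-1}\eta_{\varepsilon_i}(\xi_{\varepsilon_{i+1}}).$$
By \eqref{eq-adj} the polynomial is non-zero. Since $G$ is countable, some $t\in\C$ is a root of none of these polynomials, and then $\rho_t$ separates $H$ from $G-H$.
\end{proof}

Our first application concerns graph products.

\begin{proposition}\label{prop-gp}
Let $\CG$ be the graph product of groups $F_v$ over a finite graph $\Lambda$. Let $H$ be a group acting by automorphisms on each $F_v$, and hence on $\CG$. If $H$ is separated in $F_v\rtimes H$ for every $v$, then $\CG\rtimes H$ has a representation that is faithful on $\CG$.
\end{proposition}

\begin{proof}
For $\Delta\subset\Lambda$, let $G_\Delta$ be the subgroup of $G=\CG\rtimes H$ generated by $H$ and the $F_v$ with $v\in\Delta$. Killing the remaining vertex groups defines a retraction $G\to G_\Delta$. We prove by induction on the size of $\Lambda$ that every $G_\Delta$ is separated in $G$; the case $\Delta=\varnothing$ gives the proposition.

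If $\Delta=\Lambda$ there is nothing to prove. Otherwise choose $v\notin\Delta$, and consider the splitting
$$G=G_{\Lambda-v}*_{G_{\lk(v)}}G_{\st(v)}.$$
Both $G_{\lk(v)}$ and $G_\Delta$ are separated from their complements in $G_{\Lambda-v}$, by induction and the retraction onto $G_{\Lambda-v}$. The retraction onto $F_v\rtimes H$ sends $G_{\lk(v)}$ into $H$, and sends $G_{\st(v)}-G_{\lk(v)}$ outside $H$. So $G_{\lk(v)}$ is also separated from $G_{\st(v)}-G_{\lk(v)}$. Now apply Lemma \ref{lem-tree} to the Bass--Serre tree.
\end{proof}

\section{Proof of Theorem \ref{thm-twist}}\label{s:twist}

We will prove the following more precise statement.

\begin{proposition}\label{prop-twist}
With the notation of Theorem \ref{thm-twist}, the subgroup $H$ is separated in $G=F\rtimes H$.
\end{proposition}

This gives a representation that is faithful on $F$. Its sum with a faithful representation of $G/F\cong\Z^{2m}$ is faithful on $G$, which proves Theorem \ref{thm-twist}.

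We begin by writing $G$ as a graph of groups. Let $\Sigma=\{0,1,\bar1,\dots,m,\bar m\}$ and $T=\langle a\rangle\times H\le G$. For $\tau=a^kh\in T$, define integers $\theta_s=\theta_s(\tau)$, $s\in\Sigma$, by
\begin{equation}\label{eq-coord}
\theta_0=k,\qquad\tau x_i\tau^{-1}=a^{\theta_i}x_ia^{-\theta_{\bar i}}.
\end{equation}
These coordinates identify $T$ with $\Z^\Sigma$, and $a$ with $\mathbf 1=(1,\dots,1)$. Let $T_s=\{\theta_s=0\}$, so that $T_0=H$ and $T=T_s\times\langle a\rangle$ for every $s$. The group $G$ is generated by $T$ and the $x_i$, subject to the relations in \eqref{eq-coord}. For $\tau=a$ those relations are trivial, so they reduce to
\begin{equation}\label{eq-hnn}
x_i^{-1}\tau x_i=a^{-\theta_{\bar i}(\tau)}\tau\qquad(\tau\in T_i).
\end{equation}
Thus $G$ is a multiple HNN extension of $T$, in which $x_i$ conjugates $T_i$ to $T_{\bar i}$ by projecting along $\mathbf 1$.

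To use Lemma \ref{lem-tree}, we need a representation of $T$ that detects each coordinate $\theta_s$ and extends to $G$. Put $E=\C^\Sigma$, $E_s=\{\theta_s=0\}$ and $\bar E=E/\C\mathbf 1$. The quotient map identifies each $E_s$ with $\bar E$.

By a \emph{module} over a vector space $U$ we mean a vector space $M$ with a linear map $N:U\to\End(M)$. For a subspace $K\subset U$, let $M(U,K)$ be the module $\C\oplus U/K$ with
$$N(u)(c,y)=(0,\,cu+K).$$
Note that $N(u)N(u')=0$ for all $u,u'$. For a permutation $\sigma$ of $\Sigma$, let $K_\sigma\subset E$ be the space of functions that are constant on each cycle of $\sigma$, and let $\bar K_\sigma$ be its image in $\bar E$. We define
$$M=\bigoplus_{(\sigma,j)}M(E,\,K_\sigma\cap E_j),$$
where the sum runs over all permutations $\sigma$ of $\Sigma$ and all fixed points $j$ of $\sigma$.

\begin{lemma}\label{lem-module}
The restriction of $M$ to $E_s$, viewed as a module over $\bar E$, does not depend on $s\in\Sigma$ up to isomorphism.
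\end{lemma}

\begin{proof}
For a subspace $K\subset E$, the map $E_s/(K\cap E_s)\to E/K$ is injective, with cokernel $E/(E_s+K)$. So the restriction of $M(E,K)$ to $E_s$ is $M(E_s,K\cap E_s)$ if $K\not\subset E_s$. If $K\subset E_s$, there is one additional one-dimensional summand, on which $E_s$ acts as zero.

Take $K=K_\sigma\cap E_j$. If $j=s$ then $K\subset E_s$. If $j\ne s$ then $K$ contains the indicator function of the cycle of $s$, so $K\not\subset E_s$. Hence the additional summand occurs $(|\Sigma|-1)!$ times in total.

Let $\sigma'=\sigma$ if $j=s$. Otherwise, let $\sigma'$ be obtained from $\sigma$ by inserting the fixed point $j$ into the cycle of $s$, immediately after $s$. In both cases $K\cap E_s=K_{\sigma'}\cap E_s$, and this subspace corresponds to $\bar K_{\sigma'}$. Since $j=\sigma'(s)$, the map $(\sigma,j)\mapsto\sigma'$ is a bijection onto the set of all permutations of $\Sigma$. The restriction of $M$ is therefore
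$$\C^{(|\Sigma|-1)!}\ \oplus\ \bigoplus_{\sigma'}M(\bar E,\bar K_{\sigma'}),$$
with the zero action on the first summand.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-twist}]
The map $\tau\mapsto1+N(\tau)$ is a representation of $T\subset E$ on $M$. By Lemma \ref{lem-module}, for each $i$ there is $A_i\in\GL(M)$ with $A_i^{-1}N(\tau)A_i=N(\tau')$ whenever $\tau\in E_i$ and $\tau'\in E_{\bar i}$ have the same image in $\bar E$. In view of \eqref{eq-hnn}, setting $x_i\mapsto A_i$ extends the representation to $G$.

Let $s\in\Sigma$. The summand of $M$ indexed by $(\mathrm{id},s)$ is $M(E,E_s)$, on which $\tau\in T$ acts by the matrix
$$\begin{pmatrix}1&0\\ \theta_s(\tau)&1\end{pmatrix}.$$
Let $\xi$ be the first basis vector of this summand, and let $\eta$ be its second coordinate, extended by zero to $M$. Both are fixed by $T_s$, and $\eta(\tau\xi)=\theta_s(\tau)$. Thus $T_s$ is separated from $T-T_s$.

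For $s\ne0$ this is the hypothesis of Lemma \ref{lem-tree} on the edge groups of the Bass--Serre tree. For $s=0$ it is the hypothesis on $H$. The proposition follows.
\end{proof}

\section{Proof of Theorem \ref{thm-main}}\label{s:main}

Clearly ii) implies iii), and iii) implies i) by Theorem \ref{thm-non}. So let $\Gamma$ have no SIL and satisfy (C). We must show that $\Aut(A_\Gamma)$ is linear over $\C$.

\subsection{Reductions}
If $\Gamma$ is a join, then domination and SILs within a join factor may be computed either in that factor or in $\Gamma$. Let $\Gamma'$ be obtained by deleting the central vertices, so that $A_{\Gamma'}$ is the quotient of $A_\Gamma$ by its centre. As the centre injects into the abelianization, $\Aut(A_\Gamma)$ embeds in $\GL(n,\Z)\times\Aut(A_{\Gamma'})$, where $n$ is the number of vertices. We may thus assume that $\Gamma$ has no central vertex. By (C), no vertex then dominates a neighbour.

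Suppose next that $u\ne v$ dominate each other. They are non-adjacent and have the same link $L$, so each is isolated in $\Gamma-L$. Since there is no SIL, $\Gamma$ is the join of $\{u,v\}$ and $L$. Each transvection and each partial conjugation now involves only one of the two join factors, and so
$$\SAut^0(A_\Gamma)\le\Aut(F_2)\times\Aut(A_L).$$
The group $\Aut(F_2)$ is linear over $\C$ \cite{DFG,Krammer}. By induction, it suffices to treat graphs satisfying the following condition, which we assume for the rest of the section:
\begin{enumerate}
\item[$(*)$] $\Gamma$ has no SIL and no central vertex, no vertex dominates a neighbour, and no two distinct vertices dominate each other.
\end{enumerate}

For a vertex $a$, let $X_a=\{x\ne a\mid x\le a\}$. For a vertex $x$, let $\mathcal D(x)=\{a\mid x\in X_a\}$. If $x\in X_a$, then $x$ and $a$ are non-adjacent and $\lk(x)\subset\lk(a)$. In particular $X_a\cup\{a\}$ spans no edge, so it generates a free subgroup $F_a$ of $A_\Gamma$. The next two lemmas are standard consequences of the absence of SILs, compare \cite{CRSV,Sale}; we include the short proofs.

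\begin{lemma}\label{lem-dom}
Let $x\in X_a$. Then:
\begin{itemize}
\item[i)] the vertices in $\mathcal D(x)$ are pairwise adjacent;
\item[ii)] $\mathcal D(a)=\varnothing$;
\item[iii)] $\Gamma-\st(x)$ is connected;
\item[iv)] if $z\notin\st(a)$ and $z\ne x$, then $x$ and $a$ lie in the same component of $\Gamma-\st(z)$.
\end{itemize}
\end{lemma}

\begin{proof}
If $b,b'\in\mathcal D(x)$ are distinct, then $\{x\}$ is a component of $\Gamma-(\lk(b)\cap\lk(b'))$. So $b$ and $b'$ are adjacent, which is i).

Suppose that $b\in\mathcal D(a)$. Then $b\ne x$ by $(*)$, so $b\in\mathcal D(x)$. By i), $b$ is a neighbour of $a$ that dominates it, contradicting $(*)$. This proves ii).

For iii), note that $\lk(x)=\lk(x)\cap\lk(a)$, so that a component of $\Gamma-\st(x)$ not containing $a$ would give a SIL.

Finally, let $z$ be as in iv). It is not adjacent to $x$, because $\lk(x)\subset\lk(a)$, and by i) it does not dominate $x$. Hence $x$ has a neighbour outside $\st(z)$, and this neighbour is also adjacent to $a$.
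\end{proof}

\begin{lemma}\label{lem-comm}
The partial conjugations $\pi_{v,C}$ and $\pi_{w,D}$ commute unless $v\in D$ and $w\in C$.
\end{lemma}

\begin{proof}
If $v,w$ are equal or adjacent, then they commute and are fixed by both automorphisms, and the claim is clear. Otherwise, we may assume by symmetry that $w\notin C$. Then $C$ is disjoint from $\st(w)$. As there is no SIL, $C$ is not a component of $\Gamma-(\lk(v)\cap\lk(w))$, so some vertex of $C$ has a neighbour in $\lk(v)-\st(w)$. Therefore $C\cup\{v\}$ lies in a single component of $\Gamma-\st(w)$, and so is either contained in $D$ or disjoint from $D$. In both cases the two automorphisms commute, as one checks on the vertices.
\end{proof}

\subsection{An embedding into a graph product}
Let $\Lambda$ be the graph whose vertices are the pairs $(a,C)$, with $C$ a component of $\Gamma-\st(a)$. Two distinct vertices $(a,C)$ and $(b,D)$ are adjacent unless $a\in D$ and $b\in C$. Let $\CG$ be the graph product over $\Lambda$ whose vertex group at $(a,C)$ is a copy $F_{a,C}$ of $F_a$. We write $g_{a,C}$ for the copy of $g\in F_a$.

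For fixed $a$, the groups $F_{a,C}$ commute with one another, so
$$\delta_a:F_a\to\CG,\qquad\delta_a(g)=\prod_Cg_{a,C}$$
is a homomorphism. The images of $\delta_a$ and $\delta_b$ commute if $a$ and $b$ are adjacent. For each vertex $v$ of $\Gamma$, set
\begin{equation}\label{eq-phi}
\Phi(v)=\delta_v(v)\prod_{a\in\mathcal D(v)}\delta_a(v).
\end{equation}
By Lemma \ref{lem-dom}~i), the order of the factors indexed by $\mathcal D(v)$ is irrelevant.

\begin{lemma}
The map $\Phi$ extends to an injective homomorphism $A_\Gamma\to\CG$.
\end{lemma}

\begin{proof}
Let $u,v$ be adjacent. Every vertex of $\{u\}\cup\mathcal D(u)$ is adjacent to $v$, and hence to every vertex of $\{v\}\cup\mathcal D(v)$. So $\Phi(u)$ and $\Phi(v)$ commute, and $\Phi$ extends to a homomorphism.

By Lemma \ref{lem-comm}, there is a homomorphism $\Psi:\CG\to\Aut(A_\Gamma)$ that sends $a_{a,C}$ to $\pi_{a,C}$ and kills $x_{a,C}$ for all $x\in X_a$. We have $\Psi\Phi(v)=\iota_v$ for every vertex $v$. Since $A_\Gamma$ has trivial centre, $\Phi$ is injective.
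\end{proof}

Let $H_{a,C}$ be the group of automorphisms of $F_{a,C}\cong F_a$ that fix $a$ and send each $x\in X_a$ to an element of the form $a^kxa^l$. The product $H=\prod H_{a,C}$ acts on $\CG$, each factor acting on its own vertex group and trivially on the others.

\begin{lemma}\label{lem-equiv}
Let $\alpha$ be a transvection or a partial conjugation of $A_\Gamma$. Then there is $\hat\alpha\in\CG\rtimes H$ such that $\hat\alpha\,\Phi(g)\,\hat\alpha^{-1}=\Phi(\alpha(g))$ for all $g\in A_\Gamma$.
\end{lemma}

\begin{proof}
It suffices to verify the identity on vertices.

Suppose first that $\alpha=t_{xa}$, where $x\in X_a$. Let $\hat\alpha\in H$ act by $x\mapsto xa$ on each $F_{a,C}$, fixing all other generators of $\CG$. It fixes $\Phi(v)$ for $v\ne x$, and by Lemma \ref{lem-dom}~i) it sends $\Phi(x)$ to $\Phi(x)\delta_a(a)$. By Lemma \ref{lem-dom}~ii), $\delta_a(a)=\Phi(a)$, as required.

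Now let $\alpha=\pi_{z,D}$. If $\mathcal D(z)\ne\varnothing$, then $\alpha=\iota_z$ by Lemma \ref{lem-dom}~iii), and we take $\hat\alpha=\Phi(z)$. So assume that $\mathcal D(z)=\varnothing$, in which case $\Phi(z)=\delta_z(z)$. Observe that $\alpha$ preserves $F_z$. Let $h\in H$ act as $\alpha$ on $F_{z,C}$ for $C\ne D$, as $\iota_z^{-1}\alpha$ on $F_{z,D}$, and trivially on the other vertex groups. We set $\hat\alpha=z_{z,D}\,h$. Conjugation by $\hat\alpha$ has the following effect:
\begin{enumerate}
\item[(a)] it sends $\delta_z(g)$ to $\delta_z(\alpha(g))$, for all $g\in F_z$;
\item[(b)] it fixes the image of $\delta_a$ pointwise, if $a\ne z$ and $a\notin D$;
\item[(c)] it agrees on the image of $\delta_a$ with conjugation by $\Phi(z)$, if $a\in D\cup\lk(z)$.
\end{enumerate}
Indeed, (a) is immediate from the choice of $h$. Parts (b) and (c) hold because $z_{z,C}$ commutes with the image of $\delta_a$ whenever $a\ne z$ and $a\notin C$.

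Let $v\in D$. By Lemma \ref{lem-dom}~iv), every vertex of $\{v\}\cup\mathcal D(v)$ lies in $D\cup\st(z)$. So by (a) and (c), each factor in \eqref{eq-phi} is conjugated by $\Phi(z)$, and $\Phi(v)$ is sent to $\Phi(zvz^{-1})$.

Let $v\notin D$. Then no vertex of $\mathcal D(v)$ lies in $D$: this is trivial if $v=z$, and otherwise follows from Lemma \ref{lem-dom}~iv). So by (a) and (b), each factor in \eqref{eq-phi} is fixed.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm-main}]
By Proposition \ref{prop-twist}, $H_{a,C}$ is separated in $F_{a,C}\rtimes H_{a,C}$. By Lemma \ref{lem-basic}~ii), $H$ is then separated in $F_{a,C}\rtimes H$. Proposition \ref{prop-gp} provides a representation $\rho$ of $\CG\rtimes H$ that is faithful on $\CG$.

Let $\mathcal A$ be the linear span of the matrices $\rho\Phi(g)$, $g\in A_\Gamma$. We claim that for every $\alpha\in\SAut^0(A_\Gamma)$ there is a linear automorphism of $\mathcal A$ sending each $\rho\Phi(g)$ to $\rho\Phi(\alpha(g))$. For the generators, it is conjugation by $\rho(\hat\alpha)$, by Lemma \ref{lem-equiv}; the general case follows by composition. Such a map is unique, so we obtain a homomorphism $\SAut^0(A_\Gamma)\to\GL(\mathcal A)$. It is injective because $\rho\Phi$ is. Hence $\Aut(A_\Gamma)$ is linear over $\C$.
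\end{proof}

\section{Graph manifolds}\label{s:graph}

In this section we prove Theorem \ref{thm-graph}. Fundamental groups of closed geometric $3$-manifolds are linear over $\C$ \cite{AFW}, so let $M$ be a closed non-geometric graph manifold. We are free to pass to finite covers.

By \cite[Lemma 2.1]{KL}, we may assume that $M$ is orientable and that each Seifert piece of its JSJ decomposition is a product $\Sigma_v\times S^1$, with $\Sigma_v$ a compact orientable surface of genus at least two. On each JSJ torus, the fibres of the two adjacent pieces are linearly independent in homology. If the graph dual to the decomposition is not bipartite, we pass to the cover of $M$ induced by its bipartite double cover; this does not change the pieces.

Thus $G=\pi_1(M)$ is the fundamental group of a finite bipartite graph of groups, with vertex groups $G_v=\pi_1(\Sigma_v)\times\langle f_v\rangle$. Here
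$$\pi_1(\Sigma_v)=\Big\langle a_1,b_1,\dots,a_g,b_g,\ c_{v,e}\ \Big|\ \prod_i[a_i,b_i]\prod_ec_{v,e}=1\Big\rangle,$$
where $e$ runs over the edges at $v$. The edge groups are $G_e=\langle c_{v,e},f_v\rangle\cong\Z^2$.

Let $Q=\GL(4,\C)/\{\pm1\}$. If homomorphisms $G_v\to Q$ are given, and for every edge $e$ their two restrictions to $G_e$ are conjugate in $Q$, then there is a homomorphism $G\to Q$ whose restriction to each $G_v$ is conjugate to the given one. We use this to represent one piece at a time, absorbing its boundary values in a Heisenberg group on the nearby pieces.

\begin{lemma}\label{lem-piece}
For each vertex $v$ there is a representation $\rho_v$ of $G$ such that:
\begin{itemize}
\item[i)] for each edge $e$ at $v$, it separates $G_e$ from $G_v-G_e$;
\item[ii)] its kernel meets $G_v$ inside $\langle f_v\rangle$;
\item[iii)] it is faithful on $\langle f_w\rangle$ for each neighbour $w$ of $v$.
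\end{itemize}
\end{lemma}

\begin{proof}
We construct a homomorphism $G\to Q$, and let $\rho_v$ be the resulting action on $\End(\C^4)$ by conjugation.

For each edge $e$ we define a homomorphism $\ell_e:G_e\to\Q$. Suppose that $e$ has an endpoint $w$ at distance one from $v$. As the graph is bipartite, its other endpoint $u$ is at distance zero or two. We let $\ell_e$ be the homomorphism with
$$\ell_e(f_w)=1,\qquad\ell_e(f_u)=0.$$
For all other edges, let $\ell_e=0$. Then, for any vertex $u$, the value $\lambda_u=\ell_e(f_u)$ is the same for all edges $e$ at $u$: it is $1$ if $u$ is a neighbour of $v$, and $0$ otherwise.

Write $E_{ij}$ for the matrix units, and put $N=E_{13}$. For $u\ne v$, define $G_u\to Q$ by
$$f_u\mapsto\exp(\lambda_uN),\quad c_{u,e}\mapsto\exp\big(\ell_e(c_{u,e})N\big),\quad a_1\mapsto\exp(sE_{12}),\quad b_1\mapsto\exp(E_{23}),$$
with the other $a_i,b_i$ sent to $1$. All these matrices commute with $N$, and $[a_1,b_1]$ is sent to $\exp(sN)$. So we obtain a homomorphism by taking $s=-\sum_e\ell_e(c_{u,e})$. Its restriction to each edge group $G_e$ at $u$ is $\gamma\mapsto\exp(\ell_e(\gamma)N)$.

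It remains to treat $G_v$. Choose a complete hyperbolic structure of finite area on the interior of $\Sigma_v$. Since $\pi_1(\Sigma_v)$ is free, its holonomy lifts to $\sigma:\pi_1(\Sigma_v)\to\SL(2,\R)$. For each edge $e$ at $v$ we have $\sigma(c_{v,e})=\epsilon_e\exp(n_e)$, with $\epsilon_e=\pm1$ and $n_e\neq0$ nilpotent. As $-1$ is a commutator in $\SL(2,\C)$ and $\Sigma_v$ has positive genus, there is also $\sigma':\pi_1(\Sigma_v)\to\SL(2,\C)$ with $\sigma'(c_{v,e})=\epsilon_e$ for all $e$. Define $G_v\to Q$ to be $\sigma\oplus\sigma'$ on $\pi_1(\Sigma_v)$, and trivial on $f_v$.

In $Q$, the element $c_{v,e}$ is sent to $\exp(N_e)$, where $N_e=n_e\oplus0$. Since $\ell_e$ is non-zero and vanishes on $f_v$, the restriction to $G_e$ is $\gamma\mapsto\exp(\mu\,\ell_e(\gamma)N_e)$ for some $\mu\ne0$. The matrix $\mu N_e$ has rank one and square zero, so it is conjugate to $N$. The restrictions to every edge group therefore agree up to conjugacy, and we obtain the homomorphism $G\to Q$. We may assume that it restricts on $G_v$ to the map just defined.

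Part ii) holds because the holonomy is faithful, and iii) holds because $\lambda_w=1$. For i), take $\xi=N_e$ and $\eta(Y)=\tr(N_eY)$. Both are fixed by $G_e$, and $\eta(\xi)=0$. For $\gamma\in\pi_1(\Sigma_v)$ and $k\in\Z$,
$$\eta\big(\rho_v(\gamma f_v^k)\xi\big)=\tr\big(n_e\,\sigma(\gamma)n_e\sigma(\gamma)^{-1}\big).$$
The product of two non-zero nilpotent $2\times2$ matrices has trace zero only if they have the same kernel. So this number vanishes only if $\sigma(\gamma)$ fixes the parabolic fixed point of $\sigma(c_{v,e})$. The stabilizer of that point in $\pi_1(\Sigma_v)$ is $\langle c_{v,e}\rangle$, and i) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-graph}]
By Lemma \ref{lem-piece}~i), the action of $G$ on its Bass--Serre tree satisfies the hypothesis of Lemma \ref{lem-tree} on edge stabilizers. Let $v,w$ be adjacent vertices of the graph of groups. By ii) and iii), the representation $\rho_v\oplus\rho_w$ is faithful on $G_v$. So the trivial subgroup is separated from $G_v-\{1\}$, by Lemma \ref{lem-basic}~iii). By Lemma \ref{lem-tree} it is separated in $G$, and $G$ is linear over $\C$.
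\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-3m}]
After passing to a double cover, the group is a finite free product of a free group and of fundamental groups of compact orientable irreducible $3$-manifolds. Each factor is known to be linear over $\C$, except possibly when the manifold is a closed graph manifold \cite{AFW}, and Theorem \ref{thm-graph} covers that case. A free product of finitely many countable groups that are linear over $\C$ is again linear over $\C$; this is classical, and it is also the case of Proposition \ref{prop-gp} in which $H$ is trivial and $\Lambda$ has no edges.
\end{proof}

\end{document}
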